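\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}

\begin{document}
\title[The minimal spanning forest of $\Z^3$]{The Minimal Spanning Forest of $\Z^3$\\ Is a Single Eternal Family Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 60K35; Secondary 60C05, 05C80, 82B43}
\keywords{Minimal spanning forest, invasion percolation, vertex-shift, coalescence, correlation inequality, correlation length.}

\begin{abstract}
The minimal spanning forest of $\Z^d$ with i.i.d.\ edge labels is the graph of a vertex-shift on a unimodular network. The foil classification describes each of its components, but it does not count them. The forest is known to be connected for $d=2$ and to have infinitely many components for $d\ge 11$.

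The main result of the paper is that, for $d=3$, the forest is almost surely one tree. Equivalently, any two invasion percolation clusters of $\Z^3$ coalesce. This answers the question of Newman and Stein in dimension three.

The proof starts from an inequality valid on every finite graph. Conditioning a path to be the first open path between two vertices lowers the probability that a given set is attached to it by a factor of at most $8$. Together with recent estimates on critical percolation in $\Z^3$, this gives gluing bounds at all parameters $t\ge p_c$ and under arbitrary boundary conditions. These bounds are then used to control the ponds of an invasion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A vertex-shift sends each vertex of a network to a vertex, in a covariant way. On a unimodular network, every infinite component of the resulting graph is a tree with a selected end, called an \emph{Eternal Family Tree}. It has either two ends and finite generations, or one end and infinite generations \cite{BHK18}. This classification leaves open the first question one asks about a given dynamics: do all orbits coalesce? When the orbits are Markov chains, the answer is given by an intersection property \cite{BK26}.

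The \emph{minimal spanning forest} of $\Z^d$ is a basic example without a Markov structure. Put i.i.d.\ uniform labels on the edges, and delete every edge which carries the largest label of some cycle. Newman and Stein \cite{NS96} asked how many trees remain, and showed that this number determines the number of ground states of a strongly disordered spin glass. See also Question~6.8 of \cite{LPS06}. The forest is connected in the plane \cite{CCN85,Al95} and in slabs \cite{NTW17}. It has recently been shown to have infinitely many trees when $d\ge 11$ \cite{BGP26}. The predicted critical dimension is six \cite{JR10}, but no case with $3\le d\le 10$ had been settled.

This paper proves that the forest of $\Z^3$ is connected (Theorem~\ref{thm:main}).

The proof uses two recent estimates on critical percolation in $\Z^3$, namely quasi-multiplicativity and a volume bound \cite{QM26}. These concern the parameter $p_c$ and the unconditioned measure. An invasion, on the other hand, keeps accepting labels above $p_c$, and it moves in an environment that it has itself conditioned. Three steps are needed to pass from one to the other.

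The first step compares open paths with deterministic ones. If every deterministic path is likely to be joined to some set, then so is a random open path (Proposition~\ref{prop:transfer}). Connection probabilities of deterministic paths increase with the parameter and are not affected by what happens elsewhere. So one estimate at $p_c$ yields gluing at all higher parameters and under all boundary conditions.

The second step defines a length $L(t)$ for $t>p_c$. Closed barriers have probability bounded below up to this scale, and distinct clusters merge at an exponential rate beyond it.

The third step shows that an invasion stops using labels above $t$ before it has travelled much further than $L(t)$. Here one has to exclude long chains of small ponds. The argument exploits the fact that the labels of successive outlets are decreasing.

The paper is structured as follows. Section~\ref{sec:msf} states the theorem and lists the results quoted from the literature. Section~\ref{sec:attach} contains the inequalities for general graphs. Gluing is discussed in Section~\ref{sec:glue}, and the length $L(t)$ in Section~\ref{sec:length}. Section~\ref{sec:ponds} analyzes the ponds and proves the theorem. Connections with earlier work are collected at the end of each section.

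\section{The Minimal Spanning Forest}\label{sec:msf}

\subsection{Definition and Main Result}
Let $(U(e))_e$ be i.i.d.\ uniform labels in $[0,1]$ on the edges of $\Z^3$. The \textbf{minimal spanning forest} $\mathfrak F$ consists of the edges whose label is not the largest of any cycle. The \textbf{invasion} from a vertex $x$ starts from $\{x\}$. At each step, it \textbf{accepts} the edge of smallest label joining the current set to its complement, and adds the new endpoint.

All accepted edges belong to $\mathfrak F$, and two vertices are in the same tree if and only if their invasions meet \cite{Al95,LPS06}. For every $q>p_c$, an invasion almost surely accepts only finitely many labels above $q$ \cite{CCN85,HPS99}.

\begin{theorem}[Connectivity in Dimension Three]\label{thm:main}
The minimal spanning forest of $\Z^3$ is almost surely connected.
\end{theorem}

The proof is completed in Subsection~\ref{sec:proof}. Since critical percolation on $\Z^3$ has no infinite cluster, the trees of $\mathfrak F$ are one-ended \cite{LPS06}. Mapping each vertex to its neighbor in the direction of the end is therefore a vertex-shift. The classification in Theorem~3.10 of \cite{BHK18} and the description of ground states in \cite{NS96} give the following.

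\begin{corollary}
Almost surely, the graph of this vertex-shift is a single Eternal Family Tree, of class $\mathcal I/\mathcal I$. The highly disordered spin glass of Newman and Stein on $\Z^3$ has exactly one pair of ground states.
\end{corollary}

\subsection{Percolation Background}\label{sec:background}
An edge is \textbf{$t$-open} if its label is at most $t$, and $\PP_t$ is the law of the set of $t$-open edges. The event $\{S\lra S'\text{ in }\Omega\}$ requires an open path inside $\Omega$ from a vertex of $S$ to a vertex of $S'$. Distances are taken in the supremum norm unless otherwise stated. Let $B_r(x)$ be the ball of radius $r$, let $\partial B_r(x)$ be the sphere, and let $B_r:=B_r(0)$. Radii are rounded down. Define
\[
\pi_t(R):=\PP_t[0\lra\partial B_R],\qquad \pi_t(r,R):=\PP_t[B_r\lra \partial B_R],\qquad \pi:=\pi_{p_c}.
\]
The letters $c,C$ denote positive constants that may change from line to line.

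Besides the Harris and BK inequalities \cite{Gr99}, two correlation inequalities are used. Both hold on any finite graph with independent edges of arbitrary probabilities.
\begin{enumerate}
\item[(I1)] \cite{BHK06} Let $w$ be a vertex and $Y\not\ni w$ a set of vertices. Conditionally on $w\nlra Y$, increasing functions of the cluster of $w$ are positively correlated.
\item[(I2)] \cite{Gl24} For any three vertices, $\PP[a\lra b,\ a\lra v]^2\le 8\,\PP[a\lra b]\,\PP[a\lra v]\,\PP[b\lra v]$.
\end{enumerate}
The following facts on critical bond percolation in $\Z^3$ are also used.
\begin{enumerate}
\item[(C1)] \cite{KN24,OAI26} There is no infinite cluster at $p_c$.
\item[(C2)] \cite{Ke82} For each $\lambda>1$, one has $\inf_{n\geq 1}\pi(n,\lambda n)>0$.
\item[(C3)] \cite{QM26} For $1\le r\le R$, one has $\pi(r)\pi(r,R)\le C\pi(R)$.
\item[(C4)] \cite{QM26} For $n\ge1$, one has $\sum_{x\in B_n}\PP_{p_c}[0\lra x\text{ in }B_n]\ge cn^3\pi(n)^2$.
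\end{enumerate}
Inequality (C4) is the first-moment form of the volume estimate of \cite{QM26}, in the version that counts only the vertices reached without leaving the box.

\subsection{Bibliographical Comments}
The planar proofs of connectivity \cite{CCN85,Al95} and the proof for slabs \cite{NTW17} rely on duality or on open circuits around the origin. No analogue of such circuits exists in $\Z^3$. Estimates of the type (C4) were first obtained under a hypothesis on crossing probabilities in \cite{BCKS99}.

\section{Attaching a Set to an Open Path}\label{sec:attach}

In this section, graphs are finite and edges are open independently, with arbitrary probabilities $p_e\in[0,1]$.

\subsection{A Conditional Attachment Inequality}
Fix a vertex $w$ and a set $\Gamma\not\ni w$ of vertices, called \textbf{terminals}. For a configuration $\omega$, let $K$ be the vertex set of the cluster of $w$. Let $\omega^\circ$ be obtained from $\omega$ by closing all edges that meet $K$.

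\begin{definition}\label{def:regular}
An event $D$ is \textbf{regular} if the following two conditions hold.
\begin{enumerate}[(i)]
\item There are decreasing events $(D_T)_{T\subseteq\Gamma}$ such that $D=\{\omega^\circ\in D_{K\cap\Gamma}\}$.
\item Suppose $\omega\in D$ and an edge joins $K$ to another cluster. If one of these two clusters has no terminal, then $D$ still holds after opening the edge.
\end{enumerate}
\end{definition}

For instance, every decreasing event which is determined by the partition of $\Gamma$ into clusters is regular.

\begin{lemma}[Attachment]\label{lem:attach}
If $D$ is regular, then
\[
\PP[D,\ w\lra\Gamma]\ge\tfrac18\,\PP[D]\,\PP[w\lra\Gamma].
\]
\end{lemma}

\begin{proof}
Let $X:=\PP[w\lra\Gamma]$, $Y:=\PP[D]$ and $R:=\PP[w\lra\Gamma\mid D]$, with $R:=1$ if $Y=0$. It is enough to prove that
\[
R\ge\varphi(X),\qquad\text{where }\varphi(x):=\tfrac14\bigl(1-\sqrt{1-x}\bigr)\ge \tfrac x8 .
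\]
The proof is by induction on the number of edges with $0<p_e<1$. Let $K_0$ be the set of vertices joined to $w$ by edges of probability one. If no edge with $0<p_e<1$ meets $K_0$, then $K$ is deterministic and the claim is clear.

Otherwise, choose such an edge $e=uv$ with $u\in K_0$, and put $p:=p_e$. Superscripts $0$ and $1$ refer to the measures in which $e$ is closed and open, respectively. One may assume that $Y>0$ and $X^0<1$. Then
\[
R=\alpha R^1+(1-\alpha)R^0,\qquad \alpha:=\frac{pY^1}{pY^1+(1-p)Y^0},
\]
and $R^i\ge\varphi(X^i)$ by induction. Define
\[
y:=\frac{X^1-X^0}{1-X^0}=\PP^0[v\lra\Gamma\mid w\nlra\Gamma].
\]
The key point is the bound
\begin{equation}\label{eq:loss}
Y^0-Y^1\le y\,R^0Y^0 .
\end{equation}

To prove it, let $Z_T(K)$ be the $\PP^0$-probability of $D_T$ when all edges meeting $K$ are closed. Let $g(K)$ be the probability that $v$ is joined to $\Gamma$ off $K$, with $g(K):=0$ if $v\in K$. The function $Z_T$ is increasing and $g$ is decreasing. By regularity, opening $e$ can destroy $D$ only if $K\cap\Gamma\ne\emptyset$ and $v$ is joined to $\Gamma$ off $K$. Conditioning on $K$ and using the Harris inequality gives
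\[
Y^0-Y^1\le\sum_{T\ne\emptyset}\EE^0\bigl[1_{\{K\cap\Gamma=T\}}Z_T(K)g(K)\bigr].
\]
Fix $T$, and let $\EE_T$ denote expectation under $\PP^0[\,\cdot\mid w\nlra\Gamma\setminus T]$. Two applications of (I1) give
\[
\EE_T[1_{\{T\subseteq K\}}Z_T\,g]\le \EE_T[1_{\{T\subseteq K\}}Z_T]\,\EE_T[g],\qquad
\EE_T[g]\le\EE_T[g\mid w\nlra T]=y .
\]
Summing over $T$ yields $Y^0-Y^1\le y\,\PP^0[D,\ w\lra\Gamma]$, which is \eqref{eq:loss}.

If $R^0\ge\frac14$, then both $R^0$ and $R^1$ are at least $\varphi(X)$, and the claim follows. Assume now that $R^0<\frac14$, and put $\sigma:=y/4$. By \eqref{eq:loss}, $\alpha\ge\alpha_0:=p(1-\sigma)/(1-p\sigma)$. Let $s:=\sqrt{1-y}$ and $s':=\sqrt{1-py}$, so that
\[
\sqrt{1-X^1}=s\sqrt{1-X^0},\qquad \sqrt{1-X}=s'\sqrt{1-X^0}.
\]
It suffices to show that $\alpha_0(1-s)\ge1-s'$. This follows from $(1-\sigma)(1+s')\ge(1-p\sigma)(1+s)$. The difference of the two sides of the latter inequality is
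\[
(1-p)\,y\left(\frac{1-\sigma}{s+s'}-\frac{1+s}4\right).
\]
It is non-negative, because $4(1-\sigma)=3+s^2\ge(1+s)^2\ge(1+s)(s+s')$.
\end{proof}

\begin{corollary}\label{cor:attach}
Let $D$ be a decreasing event of positive probability which is determined by the partition of $\Gamma$ into clusters. Then, for every set $W$ of vertices,
\[
\PP[W\lra\Gamma\mid D]\ge\tfrac18\,\PP[W\lra\Gamma].
\]
\end{corollary}

\begin{proof}
One may assume $W\cap\Gamma=\emptyset$. Contract $W$ to a vertex, and let $\tilde D$ be the same condition on the partition in the contracted graph. Then $\tilde D\subseteq D$, and the two events agree on $\{W\nlra\Gamma\}$. By Lemma~\ref{lem:attach},
\[
\PP[D,\ W\nlra\Gamma]=\PP[\tilde D,\ W\nlra\Gamma]\le\bigl(1-\tfrac18\PP[W\lra\Gamma]\bigr)\PP[D].\qedhere
\]
\end{proof}

\subsection{First Paths}
Let $F$ be a subgraph of a graph $G$. The \textbf{split graph} $G_F$ is obtained by deleting the edges of $F$, and by replacing each vertex of $F$ by one leaf for each of its remaining edges. These leaves are the terminals of $G_F$. A set $W$ disjoint from $F$ is connected to the terminals in $G_F$ if and only if it is connected to $F$ in $G$.

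A path from a vertex $o$ to a set $A$ always means a simple path that meets $A$ only at its last vertex. An order on the edges at each vertex induces a lexicographic order on such paths. The smallest open one is the \textbf{first path}.

For a path $\gamma=(\gamma_0,\dots,\gamma_k)$ and $i<k$, call a leaf at $\gamma_i$ \textbf{early} if its edge precedes $\gamma_i\gamma_{i+1}$ in the order at $\gamma_i$. Then $\gamma$ is the first path if and only if it is open and no cluster of $G_\gamma$ contains
\begin{enumerate}
\item[(a)] an early leaf at some $\gamma_i$ together with a leaf at some $\gamma_j$ with $j>i$, or
\item[(b)] an early leaf together with a vertex of $A$.
\end{enumerate}
Paths from a set $S$ are defined by first contracting $S$ to a vertex.

\begin{proposition}[Transfer]\label{prop:transfer}
Let $G$ be a finite subgraph of $\Z^3$, and let $S,A,W$ be sets of vertices. On $\{S\lra A\}$, let $\gamma^*$ be the first path from $S$ to $A$ for independent uniform orders at the vertices. For a deterministic path $\gamma$, put $x(\gamma):=\PP[W\lra S\cup\gamma]$. Then
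\[
\PP[S\lra W]\ \ge\ \tfrac1{65}\,\EE\bigl[1_{\{S\lra A\}}\,x(\gamma^*)\bigr]\ \ge\ \tfrac1{65}\,\PP[S\lra A]\,\min_\gamma x(\gamma),
\]
where the minimum is over all paths from $S$ to $A$.
\end{proposition}

\begin{proof}
One may assume that $S$ is disjoint from $A\cup W$. Contract $S$ to a vertex $o$, and fix the orders for now.

For a path $\gamma$ which avoids $W$, contract $W$ to a vertex $w$ in $G_\gamma$. Let $D_\gamma$ be the event that no cluster satisfies (a), and that no cluster other than that of $w$ satisfies (b). This event is regular. Call $\gamma$ \emph{valid} if it avoids $W$, it is open, and $D_\gamma$ holds. Let $N$ be the number of valid paths.

If $\gamma$ is open and $w$ is joined to a terminal, then $S\lra W$. So Lemma~\ref{lem:attach} gives
\[
\sum_\gamma\PP[\gamma\text{ is valid}]\,x(\gamma)\le8\,\EE[N1_{\{S\lra W\}}].
\]
If $S\lra A$ and $S\nlra W$, then $\gamma^*$ is valid. Therefore,
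\[
\EE[1_{\{S\lra A\}}x(\gamma^*)]\le\PP[S\lra W]+8\,\EE[N1_{\{S\lra W\}}].
\]
It remains to show that, for each configuration, the mean of $N$ over the orders is at most $8$.

Let $\gamma_0,\dots,\gamma_i$ be a proper initial segment of a valid path. Remove it from the open subgraph of $G/W$. Call a remaining component \emph{useful} if it meets $A\setminus W$ and is joined to $\gamma_i$ by an open edge. Rank the useful components by their first such edge. By (a), the path enters a useful component through the first open edge leading to it. By (b), this component is either the first one, or it is the second one and the first one contains $w$. After a step of the latter kind, $w$ lies in no later useful component, and so the rest of the path is forced.

Now follow the path which always enters the first useful component, and stop it at $A\cup\{w\}$. Then $N-1$ is at most the number of its steps at which there are two or more useful components, one of which contains $w$. At such a step from a vertex other than $o$, the degree is at most $6$. Hence, with conditional probability at least $\frac16$, the first useful component does not contain $w$, and then no such step occurs again. So the mean of $N$ is at most $1+1+6$.
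\end{proof}

\begin{proposition}[Two Sets]\label{prop:two}
Fix the orders, and let $\gamma^*$ be the first path between two given vertices. For all sets $W_1,W_2$ and every possible value $\gamma$ of $\gamma^*$,
\[
\PP[W_1\lra W_2\mid\gamma^*=\gamma]\ge\tfrac1{64}\,\PP[W_1\lra\gamma]\,\PP[W_2\lra\gamma].
\]
\end{proposition}

\begin{proof}
Since the target is a single vertex, only (a) is relevant. Corollary~\ref{cor:attach} in $G_\gamma$ shows that $W_1\lra\gamma$ has conditional probability at least $\frac18\PP[W_1\lra\gamma]$.

On this event, condition further on the first path $\gamma'$ from $W_1$ to $\gamma$, and put $F:=\gamma\cup\gamma'\cup W_1$. The conditioning says that $\gamma$ and $\gamma'$ are open and that there is no smaller open path of either kind. Any such smaller path consists of edges of $F$ and of excursions between leaves of $G_F$. So, on $G_F$, the conditioning is a decreasing event determined by the partition of the terminals. By Corollary~\ref{cor:attach} again, $W_2\lra F$ has conditional probability at least $\frac18\PP[W_2\lra\gamma]$. This event implies $W_1\lra W_2$.
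\end{proof}

\subsection{Bibliographical Comments}
Proposition~\ref{prop:transfer} is in the spirit of the gluing inequality conjectured in \cite{KN24}. The intermediate vertex is replaced here by a whole path, at the cost of a constant. On trees, Lemma~\ref{lem:attach} is close to the comparison of percolation with conductance in \cite{Ly92}. Depth-first paths with random orders are used in \cite{Gl24}. The results of this section were derived independently of \cite{QM26}, but they may overlap with the tools behind (C3).

\section{Gluing}\label{sec:glue}

In the first two subsections, the parameter is $p_c$.

\subsection{Arm Estimates}
A crossing from $B_R$ to $\partial B_{3R}$ visits one of $C(R/r)^2$ balls of radius $r$ that cover $\partial B_{2R}$. This ball has two disjoint arms to distance $R$ from its center. So (C2), the BK inequality and then (C3) give
\begin{equation}\label{eq:arm}
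\pi(r,R)\ge c\,\frac rR\quad(1\le r\le R),\qquad
\pi(r)\le\frac{CR}{1+r}\,\pi(R)\quad(0\le r\le R,\ R\ge1).
\end{equation}

Fix $\delta\in(0,1)$, and let $Z_n$ be the number of $v\in B_{2n}$ with $v\lra\partial B_{\delta n}(v)$. Then
\begin{equation}\label{eq:moment}
\EE[Z_n^4]\le C_\delta\,\bigl(n^3\pi(n)\bigr)^4.
\end{equation}
Indeed, put disjoint balls around $v_1,\dots,v_4$ and use \eqref{eq:arm}. The probability that all four points are counted is at most $C_\delta\pi(n)^4\prod_i\sum_{j\ne i}k(v_i,v_j)$, where $k(u,v):=n/(1+\|u-v\|)$. The average of $k(u,\cdot)^2$ over $B_{2n}$ is uniformly bounded. Each term of the expanded product is indexed by a map $i\mapsto j(i)$. Summing over its leaves, and applying Cauchy--Schwarz on its cycles, shows that the term has bounded average.

By itself, \eqref{eq:arm} would lose a logarithm in the next lemma.

\begin{lemma}\label{lem:sum}
For $n\ge1$, one has $\sum_{k=0}^n\pi(k)\le Cn\pi(n)$.
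\end{lemma}

\begin{proof}
It is enough to find an integer $K$ such that $\pi(Kk)\ge\frac2K\pi(k)$ for all $k\ge1$, since the sum is then dominated by a geometric series. Suppose that this inequality fails for some $k$, and put $n:=Kk$. Then (C3) and \eqref{eq:arm} give
\begin{equation}\label{eq:fast}
\pi(a,b)\le C\,\frac{\pi(n)}{\pi(k)}\cdot\frac{\pi(k)}{\pi(a)}\cdot\frac{\pi(b)}{\pi(n)}\le C\,\frac ab\qquad(k\le a\le b\le n).
\end{equation}
It is shown below that this is impossible for large $K$. No constant depends on $K$ or $k$.

Let $\mathcal B$ be the set of $v\in B_{4n}$ joined to $\partial B_n(v)$ by two edge-disjoint open paths. For $k\le s\le n/100$, tile space by cubes $Q$ of side $s$. Let $E_Q$ be events of probability at most $\eta$, depending on the edges within distance $5s$ of $Q$. By independence, the BK inequality and \eqref{eq:fast},
\begin{equation}\label{eq:cubes}
\EE\,\#\{Q:\ Q\cap\mathcal B\ne\emptyset,\ E_Q\text{ holds}\}\le C(n/s)^3(s/n)^2\eta=C\eta\,n/s .
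\end{equation}
A crossing from $B_n$ to $\partial B_{5n}$ contains a path in $\mathcal B$ from $\partial B_{2n}$ to $\partial B_{4n}$. Apply (C2), and \eqref{eq:cubes} with $s=k$ and $\eta=1$. One gets constants $c_0>0$ and $M\in\mathbb N$ such that the following holds with probability at least $c_0$. There is a polygonal curve from $\partial B_{2n}$ to $\partial B_{4n}$, of Euclidean length at most $Mn$, which stays within distance $4k$ of $\mathcal B$.

Let $m$ be a large integer. Put $J:=10Mm$ and $s_j:=n/(100m^j)$, and assume $K\ge100m^J$. Cut the curve into arcs of length $s_j$, the last one being possibly shorter. The total length of the chords increases with $j$ and is at most $Mn$. So, for some $j<J$, it increases by at most $n/(10m)$ from $j$ to $j+1$. Put $s:=s_j$.

Discard the arcs whose chord is shorter than $s/(10M)$. Also discard those for which the refinement adds more than $s/m$ to the length. The discarded chords have total length at most $n/5+s$. So the norms of the points of the remaining chords cover a set of measure at least $n$. For a remaining arc, the vertices of the refinement are within distance $s/\sqrt m$ of the chord. Hence each point of the chord is within distance $b:=6s/\sqrt m$ of $\mathcal B$.

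Let $A$ be a large constant. Let $E_Q$ be the event that some segment of length $s/(10M)$, lying within distance $2s$ of $Q$, has each of its points within distance $b$ of a vertex with an arm of length $Ab$. The previous paragraph provides at least $cn/s$ cubes that meet $\mathcal B$ and satisfy $E_Q$.

Up to an error $b$, there are at most $Cm^3$ segments. Along each of them, $E_Q$ forces $c\sqrt m$ disjoint annuli to be crossed. By \eqref{eq:fast}, $A$ can be chosen so that each crossing has probability at most $\frac12$. So $\PP[E_Q]\le Cm^32^{-c\sqrt m}$. Now \eqref{eq:cubes}, Markov's inequality and a sum over $j<J$ give $c_0\le Cm^42^{-c\sqrt m}$. This is false for large $m$.
\end{proof}

\subsection{Connecting Two Deterministic Paths}
A sequence $u_1,\dots,u_n$ is \textbf{spread} if $\|u_i-u_j\|\ge|i-j|$ for all $i,j$. Every path of diameter at least $n$ contains such a sequence.

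\begin{lemma}\label{lem:hit}
Let $\Omega$ be finite, $S\subseteq\Omega$, and $h(u):=\PP[u\lra S\text{ in }\Omega]$. Let $u_1,\dots,u_n\in\Omega$ be spread, and assume that $h(u_i)\ge\lambda>0$ for $m$ indices $i$. Then
\[
\PP[S\lra\{u_1,\dots,u_n\}\text{ in }\Omega]\ge c\min\Bigl(1,\frac{m\lambda}{n\pi(n)}\Bigr).
\]
\end{lemma}

\begin{proof}
By the BK inequality, $u$ and $v$ are connected in the contracted graph $\Omega/S$ with probability at most $\pi(\|u-v\|/3)^2+h(u)h(v)$. So (I2) in $\Omega/S$ gives, for any two of the $m$ indices,
\[
\frac{\PP[u_i\lra S,\ u_j\lra S]}{h(u_i)h(u_j)}\le3+\frac3\lambda\,\pi(|i-j|/3).
\]
The sum of $1_{\{u_i\lra S\}}/h(u_i)$ over these indices has mean $m$. By Lemma~\ref{lem:sum}, its second moment is at most $3m^2+Cmn\pi(n)/\lambda$. The claim follows from Cauchy--Schwarz.
\end{proof}

\begin{proposition}[Local Gluing]\label{prop:local}
If $\beta,\beta'\subseteq B_{4n}$ are deterministic paths of diameter at least $n$, then $\PP[\beta\lra\beta'\text{ in }B_{32n}]\ge c$.
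\end{proposition}

\begin{proof}
One may assume that $n$ is large. By \eqref{eq:arm}, for $x\in B_n$,
\[
\PP[0\lra x]\le C\pi(n)^2n^2/(1+\|x\|)^2 .
\]
Together with (C4), this gives a constant $\delta>0$ and a set $\mathcal G\subseteq B_n\setminus B_{\delta n}$ such that
\begin{equation}\label{eq:G}
|\mathcal G|\ge cn^3,\qquad\PP[0\lra x\text{ in }B_n]\ge c\,\pi(n)^2\quad(x\in\mathcal G).
\end{equation}
Put $N:=6n$ and $h(x):=\PP[x\lra\beta\text{ in }B_{5N}]$. For $0<\lambda\le1$, define $E_\lambda:=\{x:h(x)\ge\lambda\pi(n)\}$.

\emph{Step 1: there is a constant $\lambda_0>0$ with $|E_{\lambda_0}\cap B_N|\ge cn^3$.}
Choose a spread sequence $u_1,\dots,u_n$ in $\beta$. Let $f(x)$ be the proportion of indices with $u_i-x\in\mathcal G$. Then $f$ is supported in $B_{5n}$, and its sum is $|\mathcal G|$. So $f\ge c$ at $cn^3$ points. At these points, Lemma~\ref{lem:hit} with $S=\{x\}$ gives $h(x)\ge c\pi(n)$.

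\emph{Step 2: there is a constant $\lambda_1>0$ with $|B_N\setminus E_{\lambda_1}|\le n^3/8$.}
Condition on $0\lra\partial B_N$, and take the first path from $0$ to $\partial B_N$ for uniform orders. Let $Y$ be its first vertex of norm $I$, where $I$ is independent and uniform in $\{1,\dots,N\}$. The law of $Y$ has the symmetries of the cube. In particular, each coordinate of $Y$ takes each value in $\pm\{1,\dots,N\}$ with probability at least $1/(6N)$.

Apply Proposition~\ref{prop:transfer} with $S=\{x\}$, $A=\partial B_N(x)$ and $W=\beta$, and then Lemma~\ref{lem:hit}. This gives
\begin{equation}\label{eq:spread}
h(x)\ge c\lambda\,\pi(n)\,\PP[x+Y\in E_\lambda]\qquad(x\in B_{4N}).
\end{equation}

Suppose that $\lambda\le\lambda_0$ and $|B_N\setminus E_\lambda|>n^3/8$. Let $d(v)$ be the number of $x\in B_{3N}$ such that exactly one of $x$ and $x+v$ lies in $E_\lambda$. There are at least $cn^6$ pairs in $B_N$ with exactly one point in $E_\lambda$. Join each such pair coordinate by coordinate, using steps $2ie_j$ with $|i|\le N$ and unit steps $e_j$. For every $y$ with $y_1=i$, one has $2ie_1=(y_1,y_2,y_3)+(y_1,-y_2,-y_3)$, and similarly for the other coordinates. Averaging these decompositions with the law of $Y$ gives
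\[
\EE[d(Y)]+\sum_{j=1}^3d(e_j)\ge cn^3 .
\]
Since $Y$ is symmetric, there are $cn^3$ points $x\in B_{4N}\setminus E_\lambda$ which either have a neighbor in $E_\lambda$ or satisfy $\PP[x+Y\in E_\lambda]\ge c$. All of them lie in $E_{c\lambda}$, by the Harris inequality in the first case and by \eqref{eq:spread} in the second. The constants do not depend on $\lambda$. So the replacement of $\lambda$ by $c\lambda$ can be repeated only a bounded number of times, which proves Step~2.

\emph{Step 3.}
Let $E$ be the intersection of $E_{\lambda_1}$ with the corresponding set for $\beta'$. For $a\in B_n$ and $b\in a+\mathcal G$, let $H_{ab}:=\{a\lra b\text{ in }B_{31n}(a)\}$. On $H_{ab}$, let $\gamma_{ab}$ be the first path from $a$ to $b$ in $B_{31n}(a)$, for a fixed order on the six directions. By \eqref{eq:G}, the measure
\[
\nu:=\sum_{a,b}\PP[H_{ab},\ \gamma_{ab}\in\cdot\,]
\]
has mass at least $cn^6\pi(n)^2$.

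The first visits of $\gamma_{ab}$ to the spheres $\partial B_i(a)$, for $1\le i\le\delta n$, form a spread sequence in $B_N$. Under $\nu$, the starting point $a$ is uniform in $B_n$ and independent of $\gamma-a$. By Step~2, the mean proportion of this sequence outside $E$ is therefore at most $\frac14$. So, on at least half of the mass of $\nu$, at least half of the sequence lies in $E$.

For such a path $\gamma$, Lemma~\ref{lem:hit} and \eqref{eq:arm} show that each of $\beta$ and $\beta'$ is connected to $\gamma$ in $B_{30n}\subseteq B_{31n}(a)$ with probability at least $c$. Let $H:=\{\beta\lra\beta'\text{ in }B_{32n}\}$. By Proposition~\ref{prop:two},
\[
cn^6\pi(n)^2\le\sum_{a,b}\PP[H_{ab}\cap H]\le\EE[Z_n^21_H].
\]
Cauchy--Schwarz and \eqref{eq:moment} now give $\PP[H]\ge c$.
\end{proof}

\subsection{Gluing Shells}
\begin{definition}
A \textbf{shell} is a translate of $\Sigma(a,b):=\{x:a\le\|x\|\le b\}$. A \textbf{crossing} of a shell is a path in it that joins its two boundary spheres. A shell $\Sigma$ is \textbf{$\kappa$-gluing at level $t$} if $\PP_t[\beta\lra\beta'\text{ in }\Sigma]\ge\kappa$ for all deterministic crossings $\beta,\beta'$.
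\end{definition}

This property is preserved when $t$ increases.

\begin{proposition}\label{prop:thick}
There is $\kappa_0>0$ such that $\Sigma(r,2r)$ is $\kappa_0$-gluing at level $t$ for all $r\ge1$ and $t\ge p_c$.
\end{proposition}

\begin{proof}
One may assume that $t=p_c$ and that $r$ is large. Let $n:=\lfloor r/200\rfloor$. On $\partial B_{3r/2}$, choose a bounded number of points $z_0,\dots,z_J$ with $z_0\in\beta$, $z_J\in\beta'$ and $\|z_{j+1}-z_j\|\le n$. Choose paths $\alpha_j\subseteq B_n(z_j)$ of diameter at least $n$, with $\alpha_0\subseteq\beta$ and $\alpha_J\subseteq\beta'$.

If $\gamma$ is a path from $\beta$ to $\alpha_j$, then $\beta\cup\gamma$ contains a path of diameter at least $n$ in $B_{2n}(z_j)$. So Propositions~\ref{prop:transfer} and~\ref{prop:local} give $\PP[\beta\lra\alpha_{j+1}]\ge c\,\PP[\beta\lra\alpha_j]$, all connections being in the shell. The claim follows by induction on $j$.
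\end{proof}

\begin{proposition}[Merging in Shells]\label{prop:merge}
Let a finite set $\Omega$ contain $m$ disjoint concentric shells, each $\kappa$-gluing at level $t$. Let $\PP$ be any product measure on the edges of $\Omega$ which agrees with $\PP_t$ on the shells. Let $S_1,S_2\subseteq\Omega$ lie both inside all the shells, or both outside all of them, where the nearest boundary sphere is allowed. Let $A$ be the farthest boundary sphere. Then, for connections in $\Omega$,
\begin{enumerate}[(i)]
\item $\PP[S_1\lra S_2]\ge c\kappa\,\PP[S_1\lra A]\,\PP[S_2\lra A]$, provided $m\geq 1$;
\item $\PP[S_1\lra A,\ S_2\lra A,\ S_1\nlra S_2]\le(1-c\kappa)^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i). Every path from $S_1$ or $S_2$ to $A$ crosses the first shell. Proposition~\ref{prop:transfer} gives $\PP[S_2\lra\gamma]\ge\frac\kappa{65}\PP[S_2\lra A]$ for every path $\gamma$ from $S_1$ to $A$. A second application, with $S=S_1$ and $W=S_2$, proves the claim.

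(ii). Number the shells starting from the side of $S_1$ and $S_2$. Let $\Omega_j$ be the part of $\Omega$ up to the far sphere $A_j$ of the $j$-th shell. Let $E_j$ be the event in (ii) for $\Omega_j$ and $A_j$. The event to be bounded implies every $E_j$.

Condition on the edges of $\Omega_j$ which are not in the $j$-th shell. They determine $E_1,\dots,E_{j-1}$. If one of the events $S_i\lra A_j$ has conditional probability below $\frac12$, then so does $E_j$. Otherwise, (i) bounds the conditional probability of $E_j$ by $1-c\kappa$.
\end{proof}

\subsection{Bibliographical Comments}
The first bound in \eqref{eq:arm} is the argument of van den Berg and Kesten \cite{BK85}. The proof of Lemma~\ref{lem:sum} uses the idea of Aizenman and Burchard \cite{AB99} that random curves cannot contain many straight runs. No priority is claimed for the statements of this section at $p_c$, which are closely related to \cite{QM26}. What is needed below is their validity at all higher levels and under arbitrary boundary conditions.

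\section{A Correlation Length}\label{sec:length}

\subsection{Statements}
The main tool of this section says that, if $\pi_t$ is almost constant over a fixed range of scales, then arbitrarily large shells of fixed thickness are gluing. It is essential that the constants do not depend on $t$.

\begin{proposition}\label{prop:plateau}
There are $\delta_0,\kappa_1>0$ and integers $K_0,K_1$ with the following property. Let $t\ge p_c$ and $\ell\in\mathbb N$ satisfy $\pi_t(K_0\ell)\ge(1-\delta_0)\pi_t(\ell)$, and let $H:=K_1\ell$. Then $\Sigma(R,R+H)$ is $\kappa_1$-gluing at level $t$ for all $R\ge H$.
\end{proposition}

\begin{definition}
For $t>p_c$, the \textbf{correlation length} $L(t)$ is the smallest integer $H\ge1$ such that $\Sigma(R,R+H)$ is $\kappa_1$-gluing at level $t$ for all $R\ge H$.
\end{definition}

\begin{proposition}[Barriers]\label{prop:barrier}
The function $L$ is finite and non-increasing, and $L(t)\to\infty$ as $t\downarrow p_c$. Moreover, there is $n_0$ such that, for each $M$, there is $c(M)>0$ with
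\[
\pi_t(n,2n)\le1-c(M)\qquad\text{whenever }L(t)\ge n_0\text{ and }n_0\le n\le ML(t).
\]
\end{proposition}

\subsection{Proofs}
Quasi-multiplicativity is first extended to all $t\ge p_c$. By Propositions~\ref{prop:transfer} and~\ref{prop:thick}, the origin is connected in $B_{2r}$ to any given crossing of $\Sigma(r,2r)$ with probability at least $c\pi_t(2r)$. Apply Proposition~\ref{prop:transfer} again, with $S=\partial B_R$, $A=B_r$ and $W=\{0\}$. This gives
\begin{equation}\label{eq:qm}
\pi_t(2r)\,\pi_t(r,R)\le C\pi_t(R)\qquad(R\ge2r\geq 2).
\end{equation}
Since $\pi_t(r,R)\ge\pi(r,R)$, it follows from \eqref{eq:arm} that
\begin{equation}\label{eq:armt}
\pi_t(k)\le\frac{C\ell}{1+k}\,\pi_t(\ell)\qquad(0\le k\le\ell,\ \ell\ge1).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:plateau}]
Let $\varepsilon>0$ be small. Constants $m'$, $\varepsilon_1$, $M$, $m\ge m'$ and $\delta_0$ will be chosen in this order. Put
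\[
r:=M\ell,\qquad D:=4^{m+1}r,\qquad K_0:=2D/\ell .
\]
Mark each vertex independently with probability $c_*/(\ell^3\pi_t(\ell))$. By \eqref{eq:armt}, the constant $c_*$ can be chosen so that this is at most one. A \emph{seed} is a marked vertex $v$ with $v\lra\partial B_\ell(v)$.

\emph{Step 1: seeds exist and are connected far away.}
The number of seeds in a ball of radius $\ell$ has mean of order one. Its second moment is bounded, by \eqref{eq:armt} and the use of disjoint balls around two vertices. So the ball contains a seed with probability at least $c$.

By independence, $B_r$ contains a seed with probability at least $1-e^{-cM^3}$. The number of seeds in $B_r$ has second moment at most $CM^6$. By the hypothesis, the expected number of seeds $v\in B_r$ with $v\nlra\partial B_{2D}(v)$ is at most $CM^3\delta_0$. So, for $M$ large and $\delta_0$ small, some marked vertex of $B_r$ is connected to $\partial B_D$ with probability at least $1-\varepsilon_1$.

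\emph{Step 2: neighboring boxes are connected.}
Cover $\partial B_D$ by $J\le C16^{m'}$ balls of radius $D/4^{m'+1}$ centered on $\partial B_D$. By the Harris inequality, one of these balls is reached inside $B_D$ from a marked vertex of $B_r$ with probability at least $1-\varepsilon_1^{1/J}$. By symmetry, its center $z$ may be taken on the face $\{x_1=D\}$. By reflection in this face, the same ball is reached inside $B_D(2De_1)$ from a marked vertex of $B_r(2De_1)$ with the same probability.

Condition on the marks. Apply Proposition~\ref{prop:merge}(ii) to the two sets of marked vertices and to the shells $z+\Sigma(4^{-j}D,2\cdot4^{-j}D)$, for $1\le j\le m'$. It follows that these two sets are connected in $B_{3D}$ with probability at least
\[
1-2\varepsilon_1^{1/J}-(1-c)^{m'}.
\]
Choose $m'$ and $\varepsilon_1$ so that this is at least $1-\varepsilon$.

\emph{Step 3: renormalization.}
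Call a site $x\in2D\Z^3$ \emph{good} if all marked vertices of $B_r(x)$ that are connected to $\partial B_D(x)$ are connected to each other in $B_D(x)$. Such vertices are seeds. Condition on the marks and on the edges of $B_{2r}(x)$, and apply Proposition~\ref{prop:merge}(ii) to each pair of seeds. The probability that $x$ is not good is then at most $CM^6(1-c)^m$. Choose $m$ so that this is at most $\varepsilon$.

Declare a bond $xy$ of $2D\Z^3$ open if $x$ and $y$ are good and some marked vertices of $B_r(x)$ and $B_r(y)$ are connected in $B_{3D}(x)\cup B_{3D}(y)$. Each bond is open with probability at least $1-3\varepsilon$. The range of dependence is an absolute constant. A path of open bonds from $x$ to $y$ yields a connection from $B_r(x)$ to $B_r(y)$ within distance $3D$ of that path.

Let $H:=80D$, $R\ge H$ and $\Sigma:=\Sigma(R,R+H)$. Choose $R'\in2D\Z$ with $|R'-R-40D|\le D$. The sites of $2D\Z^3$ on $\partial B_{R'}$ form a planar graph with bounded degrees and faces. A dual cycle of length $k$ which separates two sites passes within $Ck$ steps of one of them. So, for $\varepsilon$ small enough, the Peierls argument gives
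\begin{equation}\label{eq:surface}
\PP_t[B_r(x)\lra B_r(y)\text{ in }\Sigma]\ge\tfrac12
\end{equation}
for all distinct sites $x,y$ on $\partial B_{R'}$.

\emph{Step 4: attaching the crossings.}
Let $\beta,\beta'$ be crossings of $\Sigma$. Choose distinct sites $x,y$ on $\partial B_{R'}$ such that $\beta\cap B_{4D}(x)$ and $\beta'\cap B_{4D}(y)$ each contain a path of diameter at least $D$. The balls of radius $32D$ around $x$ and $y$ lie in $\Sigma$.

Apply Proposition~\ref{prop:transfer} in $\Sigma$ with $(S,A,W)=(B_r(y),B_r(x),\beta)$. Every path from $S$ to $A$ has a piece of diameter at least $D$ in $B_{2D}(x)$. So \eqref{eq:surface} and Proposition~\ref{prop:local} give $\PP_t[\beta\lra B_r(y)\text{ in }\Sigma]\ge c$. A second application, with $(S,A,W)=(\beta,B_r(y),\beta')$, gives $\PP_t[\beta\lra\beta'\text{ in }\Sigma]\ge c$ in the same way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
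Monotonicity is clear. For $t>p_c$, the function $\pi_t$ has a positive limit, so $L(t)<\infty$ by Proposition~\ref{prop:plateau}.

Suppose that $L(t)$ stays bounded as $t\downarrow p_c$. By continuity of the probabilities of local events, there is $H$ such that all shells $\Sigma(R,R+H)$ with $R\ge H$ are $\kappa_1$-gluing at level $p_c$. Considering two opposite radial segments gives $\pi(H,R)\ge\kappa_1$ for all large $R$. This contradicts (C1).

By Proposition~\ref{prop:plateau}, one has $\pi_t(K_0\ell)<(1-\delta_0)\pi_t(\ell)$ for every $\ell<L(t)/K_1$. Iterate this a bounded number of times and use \eqref{eq:qm}. One gets a constant $K_2$ such that $\pi_t(r,K_2r)\le\frac12$ whenever $r\ge1$ and $K_2r\le L(t)/K_1$.

Now take $r:=\lfloor\min(n/4,L(t)/K_1)/K_2\rfloor$, which is positive if $n_0$ is large. Cover $\partial B_{3n/2}$ by $C(M)$ balls of radius $r$. A crossing of $\Sigma(n,2n)$ joins one of these balls to distance $K_2r$ from its center. By the Harris inequality, there is no open crossing with probability at least $2^{-C(M)}$.
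\end{proof}

\subsection{Bibliographical Comments}
The square-root trick and the use of many shells to merge clusters are classical in supercritical percolation \cite{Gr99}. There, clusters are joined by sprinkling or by opening all edges of a box, and the constants deteriorate as $t\downarrow p_c$. Proposition~\ref{prop:transfer} replaces these operations. Concatenation through boxes with a unique crossing cluster is used for slabs in \cite{DST16}.

\section{Ponds and Coalescence}\label{sec:ponds}

\subsection{Important Edges}
For an edge $e$, let $e^-$ be its endpoint with the smaller coordinates. In this section, $\rho$ and $\ell$ range over the powers of $2$.

\begin{definition}
For $\rho\ge2$, consider the edges of $B_\rho(e^-)$ with labels smaller than $U(e)$. The edge $e$ is \textbf{$\rho$-important} if these edges connect each endpoint of $e$ to $\partial B_\rho(e^-)$, but do not connect the endpoints to each other. By convention, every edge is $1$-important. Let $a_\rho(t)$ be the probability that $e$ is $\rho$-important given $U(e)=t$.
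\end{definition}

\begin{lemma}\label{lem:important}
For all $q>p_c$ and all $\rho$,
\[
\rho^3\int_q^1a_\rho(t)\,dt\le Ce^{-c\rho/L(q)}.
\]
\end{lemma}

\begin{proof}
Let $I_\rho$ be the interval $\{t>p_c:L(t)>\rho/2\}$. The first claim is that
\begin{equation}\label{eq:window}
\rho^3\int_{I_\rho}a_\rho(t)\,dt\le C .
\end{equation}
One may assume that $\rho$ is large and $I_\rho\ne\emptyset$. Let $t^*:=\sup I_\rho$. Open the edges of $B_{\rho/2}$ in the order of their labels, up to level $t^*$. Each $\rho$-important edge in $B_{\rho/4}$ merges two distinct clusters that both join $B_{\rho/4}$ to $\partial B_{\rho/2}$.

By induction, a crossing cluster formed by $k$ such mergers contains $k+1$ disjoint crossings of $\Sigma(\rho/4,\rho/2)$. So the number of $\rho$-important edges in $B_{\rho/4}$ with label in $I_\rho$ is at most the maximal number of disjoint $t^*$-open crossings. By Proposition~\ref{prop:barrier} and the BK inequality, the latter has bounded mean. This proves \eqref{eq:window}.

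Now let $\ell/2<L(t)\le\ell\le\rho/2$. A $\rho$-important edge is also $\ell$-important. Between the radii $\ell$ and $\rho$, there are at least $c\rho/\ell-1$ disjoint shells of thickness $L(t)$, all $\kappa_1$-gluing at level $t$. Conditioning on the edges of $B_\ell(e^-)$ and using Proposition~\ref{prop:merge}(ii) gives $a_\rho(t)\le Ce^{-c\rho/\ell}a_\ell(t)$.

Since $L(t)\le L(q)$ for $t\ge q$, inequality \eqref{eq:window} at each scale $\ell$ yields
\[
\rho^3\int_q^1a_\rho(t)\,dt\le C\,1_{\{\rho<2L(q)\}}+C\sum_{\ell\le\min(\rho/2,\,2L(q))}(\rho/\ell)^3e^{-c\rho/\ell}.
\]
The claim follows.
\end{proof}

\subsection{The Level of an Invasion}
\begin{proposition}\label{prop:level}
There is a function $\varepsilon(K)$, tending to $0$ as $K\to\infty$, with the following property. Let $q>p_c$, $K\in\mathbb N$, $R:=KL(q)$ and $x\in B_{R/2}$. The probability that the invasion from $x$ accepts a label above $q$ after it has first reached $\partial B_R$ is at most $\varepsilon(K)$.
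\end{proposition}

\begin{proof}
Assume $K$ is large. Let $o_1,o_2,\dots$ be the accepted edges whose label exceeds both $q$ and all labels accepted later. These are the \textbf{outlets}. There are finitely many of them, and their labels decrease. The \textbf{pond} $P_j$ is the set of vertices invaded from the acceptance of $o_{j-1}$ (or from the start, if $j=1$) until just before the acceptance of $o_j$.

For the edges with labels below $U(o_j)$, the pond $P_j$ is the cluster of one endpoint of $o_j$. The cluster of the other endpoint is infinite. Let $\rho_j$ be the largest power of $2$ which is at most $\max(1,\frac14\operatorname{diam}P_j)$, and call it the \emph{class} of $o_j$. Then $o_j$ is $\rho_j$-important. Identify each edge $e$ with $e^-$, and put $o_0:=x$. One has
\[
\|o_j-o_{j-1}\|\le10\rho_j .
\]

On the event in the statement, some pond meets $\partial B_R$. Let $P_k$ be the first one. For $j\le k$, one has $\|o_j\|\le R+10\rho_j$.

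\emph{Large ponds.}
By Lemma~\ref{lem:important}, the probability that $\rho_j\ge R/\sqrt K$ for some $j\le k$ is at most
\[
\sum_{\rho\ge\sqrt KL(q)}C(1+R/\rho)^3e^{-c\rho/L(q)}\le CK^{3/2}e^{-c\sqrt K}.
\]
Assume from now on that $\rho_j<R/\sqrt K$ for all $j\le k$. Then $\|o_k-x\|\ge R/4$.

\emph{Selection of separated outlets.}
Let $i_1:=1$. Given $i_s$, let $j$ be the last index up to $k$ with $\rho_j=\rho_{i_s}$ and $\|o_j-o_{i_s}\|\le3\rho_{i_s}$. Stop if $j=k$, and otherwise put $i_{s+1}:=j+1$. Two selected outlets of the same class $\rho$ are at distance more than $3\rho$. Moreover,
\[
\|o_{i_{s+1}}-o_{i_s}\|\le3\rho_{i_s}+10\rho_{i_{s+1}} .
\]
Hence $13\sum_s\rho_{i_s}\ge R/4$. Keep the selected outlets only until the sum of their classes first reaches $R/52$. The tour from $x$ through the kept outlets, in their order, then has length at most $R$.

For some $\rho<R/\sqrt K$, there are at least $m:=\lceil(R/\rho)^{7/8}\rceil$ kept outlets of class $\rho$. Indeed, otherwise the sum of the classes would be at most
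\[
\sum_{\rho<R/\sqrt K}\rho\,(R/\rho)^{7/8}\le CK^{-1/16}R<R/52 .
\]
So there are $\rho$-important edges $e_1,\dots,e_m$, at mutual distances more than $3\rho$, such that
\[
U(e_1)>\dots>U(e_m)>q,\qquad\|e_1-x\|+\sum_{i<m}\|e_{i+1}-e_i\|\le R .
\]

\emph{Counting.}
There are at most $(CR/m)^{3m}$ sequences of edges satisfying the last inequality. For each separated sequence, the events of being important depend on disjoint sets of labels. So the probability that all the edges are important, with decreasing labels above $q$, equals
\[
\frac1{m!}\Bigl(\int_q^1a_\rho(t)\,dt\Bigr)^m\le\Bigl(\frac C{m\rho^3}\Bigr)^m .
\]
The total probability for a given $\rho$ is thus at most
\[
\Bigl(\frac{CR^3}{\rho^3m^4}\Bigr)^m\le\bigl(C\sqrt{\rho/R}\bigr)^m\le C\sqrt{\rho/R}.
\]
The sum of these bounds over $\rho<R/\sqrt K$ is at most $CK^{-1/4}$.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:proof}
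\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $x,y\in\Z^3$, and let $\mathcal M$ be the event that their invasions meet. Fix a large integer $K$. Let $q>p_c$ be so close to $p_c$ that $L(q)\ge n_0$ and $x,y\in B_{R/2}$, where $R:=KL(q)$.

Let $\mathcal F_R$ be the sigma-field generated by the labels of the edges having an endpoint of norm less than $R$. Let $S_x$ be the set invaded from $x$ at the time when $\partial B_R$ is first reached, and define $S_y$ similarly. Both sets are $\mathcal F_R$-measurable.

By Proposition~\ref{prop:level}, with probability at least $1-\varepsilon(K)$ there is a $q$-open path from $S_x$ to $\partial B_{2R}$. The same holds for $S_y$. By Markov's inequality, there is an event $G\in\mathcal F_R$ of probability at least $1-4\varepsilon(K)$ on which each of these two connections has conditional probability at least $\frac12$.

Given $\mathcal F_R$, the $q$-open edges have a product law which agrees with $\PP_q$ on $\Sigma(R,2R)$. So, on $G$, Propositions~\ref{prop:thick} and~\ref{prop:merge}(i) show that $S_x$ and $S_y$ are joined by a $q$-open path in $B_{2R}$ with conditional probability at least $c$. Independently of this, the shell $\Sigma(3R,6R)$ has no $q$-open crossing with probability at least $c(3K)$, by Proposition~\ref{prop:barrier}.

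Suppose that both events occur. The invasion from $x$ is infinite, so it crosses $\Sigma(3R,6R)$. It therefore accepts a label above $q$ at some time after $S_x$ is formed. At that time, no $q$-open edge leaves the invaded set. So the invaded set contains the $q$-open path from $S_x$ to $S_y$, and $\mathcal M$ occurs. Hence there is $c_K>0$, not depending on $q$, such that
\[
\PP\bigl[\,\PP[\mathcal M\mid\mathcal F_R]\ge c_K\bigr]\ge1-4\varepsilon(K).
\]

Now let $q\downarrow p_c$. Then $R\to\infty$ by Proposition~\ref{prop:barrier}, and $\PP[\mathcal M\mid\mathcal F_R]\to1_{\mathcal M}$ almost surely by L\'evy's zero-one law. So $\PP[\mathcal M]\ge1-4\varepsilon(K)$. Since $K$ is arbitrary, $x$ and $y$ are almost surely in the same tree. There are countably many pairs $(x,y)$, and the theorem is proved.
\end{proof}

\subsection{Bibliographical Comments}
Important edges and the stability of invasion under small-scale changes are studied in the plane in \cite{GPS18}, by means of four-arm estimates. No such estimate is needed here: Lemma~\ref{lem:important} counts mergers of disjoint crossings instead. In high dimensions, the distance travelled by an invasion before it reaches a given level is bounded in \cite{BGP26} by capacity methods.

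The dimension enters the present proof through (C3), (C4) and the first bound in \eqref{eq:arm}. The last one is what makes a path large enough to be hit by a critical cluster. The number of trees in the nearest-neighbor model remains open for $4\le d\le10$.

\end{document}
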